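\documentclass[12pt,oneside]{amsproc}
\usepackage{amsfonts,amssymb,amsmath}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\newcommand{\Zo}{\mathbb{Z}}
\newcommand{\Ro}{\mathbb{R}}
\newcommand{\Qo}{\mathbb{Q}}
\newcommand{\ko}{\Bbbk}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\wh}[1]{\widehat{#1}}

\newcounter{stmcounter}[section]
\renewcommand{\thestmcounter}{\thesection.\arabic{stmcounter}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[stmcounter]{Proposition}
\newtheorem{lemma}[stmcounter]{Lemma}
\newtheorem{cor}[stmcounter]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[stmcounter]{Remark}
\newtheorem{con}[stmcounter]{Construction}

\begin{document}

\title[Coxeter groups with manifold nerves]{$\ell^2$-homology of right-angled Coxeter groups with manifold nerves}
\author{Claude}
\date{Autonomous unpublished manuscript}

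\begin{abstract}
Let $L$ be a flag triangulation of a closed orientable surface of
genus $g$, and let $W$ be the right-angled Coxeter group with nerve
$L$. We prove the conjecture of Davis and Okun that the second
$\ell^2$-Betti number of $W$ equals $g$ and all others vanish. It
follows that $W$ virtually fibers, and that the same numbers describe
the growth of its homology over any field. We also prove that every
flag triangulation of a closed connected $3$-manifold satisfies
$f_1-5f_0+16\geqslant 16\beta_1$ over any field, as conjectured by
Bibby, Odesky, Wang, Wang, Zhang and Zheng. The proof of this inequality adapts the
collar model of a locally standard torus action to reflection groups.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

A finite flag simplicial complex $L$ determines a right-angled Coxeter
group $W=W_L$. This group acts on a contractible space $\Sigma$, the
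Davis complex, whose orbit space is the cone $Q$ over $L$. One has
$\Sigma=(Q\times W)/\!\sim$, in analogy with the quotient construction
of toric topology.

If $L$ is a sphere, then $\Sigma$ is a manifold, and the Singer
conjecture predicts that the $\ell^2$-Betti numbers $b^{(2)}_p(W)$
vanish outside the middle dimension. Davis and Okun \cite{DO} proved
this for spheres of dimension $2$, using Andreev's theorem on
hyperbolic polyhedra. They deduced the case of dimension $3$, and with
it the Charney--Davis inequality $f_1-5f_0+16\geqslant0$ for flag
$3$-spheres. Here $f_p$ is the number of $p$-dimensional simplices.

If $L$ is a surface of positive genus, then $\Sigma$ is singular at
its vertices, and neither Poincar\'e duality nor Andreev's theorem is
available. Akita \cite{Ak} observed that for an orientable surface of
genus $g$ the Euler characteristic of $W$ equals $g$, whatever the
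triangulation. Davis and Okun \cite[Sect.~11]{DO} conjectured that the
$\ell^2$-homology of $W$ is concentrated in degree~$2$. Recently
Avramidi, Okun and Schreve \cite[Th.~1.3]{AOS} settled the case of the
torus, with coefficients in any field, through an analysis of its
minimal flag triangulations. To our knowledge the conjecture has
remained open for every $g\geqslant2$.

For torus actions, the passage from spheres to manifolds was studied
by Ayzenberg \cite{Ay}. He replaces the orbit space $Q$ by the collar
$\partial Q\times[0,1]$ and makes identifications over one end only.
The result is a manifold with boundary, so it has an intersection
theory. The homology of $\partial Q$ enters through classes in
$H_*(\partial Q)\otimes H_*(T^n)$. These can be pushed to the free end
of the collar, and hence do not affect intersections. This gives a
geometrical explanation of the socle found by Novik and Swartz
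\cite{NS} in reduced face rings of manifolds. In Section \ref{SecCollar} we use the same model
with $W$ in place of the torus.

\begin{thm}\label{thmSurface}
Let $L$ be a flag triangulation of a closed connected orientable
surface of genus $g$. Then $b^{(2)}_2(W_L)=g$, and $b^{(2)}_p(W_L)=0$
for $p\neq2$.
\end{thm}

The proof treats all genera at once. For $g=0$ it does not use
Andreev's theorem. It does use orientability, and we make no claim
about nonorientable surfaces.

A group \emph{virtually fibers} if some subgroup of finite index maps
onto $\Zo$ with finitely generated kernel. For right-angled Coxeter
groups this property was investigated in \cite{JNW}. Call a decreasing
sequence of normal subgroups $\Gamma_j$ of finite index in $W$
\emph{exhausting} if $\Gamma_j\subseteq[W,W]$ and every subgroup of
finite index contains some $\Gamma_j$.

\begin{thm}\label{thmGrowth}
For $L$ as in Theorem \ref{thmSurface}, the group $W=W_L$ virtually
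fibers. For every field $\ko$ and every exhausting sequence,
$\dim H_p(\Gamma_j;\ko)/[W:\Gamma_j]$ tends to $g$ if $p=2$, and to
$0$ otherwise.
\end{thm}

One dimension higher, the classes carried by the boundary of the
collar give an inequality for face numbers.

\begin{thm}\label{thmThree}
Let $L$ be a flag triangulation of a closed connected $3$-manifold,
orientable or not. Then for every field $\ko$
\[
f_1(L)-5f_0(L)+16\geqslant 16\dim H_1(L;\ko).
\]
\end{thm}

This was conjectured in \cite{BOW}, where examples attaining equality
are given for every value of the Betti number. It is the flag
counterpart of the inequality $f_1-4f_0+10\geqslant10\beta_1$ of
\cite{NS}. Its proof needs Theorem \ref{thmSurface} only for spheres.

Section \ref{SecPrelim} fixes notation and states the theorems that we
quote. In Section \ref{SecComput} we attach a representation of $W$ to
a vertex of a surface and prove a positivity lemma. Section
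\ref{SecIntersect} studies the self-intersection of a cocycle with
coefficients in this representation. The two are combined in Section
\ref{SecContinuation} to prove Theorem \ref{thmSurface}. We pass to
finite covers in Section \ref{SecCovers} and give examples in Section
\ref{SecExamples}. Theorem \ref{thmThree} is proved in the last
section.

\section{Preliminaries and known results}\label{SecPrelim}

\subsection{Reflection spaces}

For the standard facts below see \cite{Da,DO}. Let $L$ be a finite
flag complex with vertex set $V$. Simplices are denoted by $I,J$, the
empty simplex is included, and $|I|$ is the number of vertices of $I$.
The group $W=W_L$ has generators $s_k$, $k\in V$, and relations
$s_k^2=1$ for all $k$ and $s_ks_l=s_ls_k$ for $\{k,l\}\in L$. It is
residually finite. Its commutator subgroup is torsion-free and has
finite index.

For $T\subseteq V$ let $W_T$ be the subgroup generated by the $s_k$,
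$k\in T$. It is the Coxeter group of the full subcomplex $K$ spanned
by $T$, and we also denote it by $W_K$. Sending the other generators
to $1$ gives a retraction $W\to W_K$. The group $W_K$ is finite
exactly when $K$ is a simplex. Links $\lk I$ and closed stars $\st I$
are full subcomplexes, since $L$ is flag.

The Davis complex $\Sigma$ is the cube complex whose $p$-cubes are the
cosets $W_Iw$ with $I\in L$, $|I|=p$. It is contractible, and $W$ acts
on it from the right. Its vertices are the elements of $W$, and its
edges are the pairs $\{w,s_kw\}$.

\begin{con}\label{conChains}
Let $U$ be a left $W$-module. Denote by $U_I$ the subspace fixed by
$W_I$, and write $U_k$ for $U_{\{k\}}$. For a full subcomplex $K$ put
\[
\Cc_p(K;U)=\bigoplus_{I\in K,\ |I|=p}U_I.
\]
The differential is the sum of the inclusions $U_I\subseteq U_J$ over
the facets $J$ of $I$, taken with simplicial incidence signs. Denote
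the homology of this complex by $\Hc_p(K;U)$.
\end{con}

Orient the cube $W_Iw$ by its edges at $w$, listed in a positive order
for $I$, and multiply this orientation by $(-1)^{\ell(w)}$, where
$\ell$ is the word length. The result does not depend on the vertex
$w$. With this convention $\Cc_*(L;\ell^2W)$ is the complex of square
summable cellular chains of $\Sigma$, up to the sign of the
differential. The von Neumann dimensions of its reduced homology
groups are the numbers $b^{(2)}_p(W)$. We work with real Hilbert
spaces, and $\dim_W$ denotes the von Neumann dimension of the
complexification. Since $\dim_W(\ell^2W)_I=2^{-|I|}$, we have
\begin{equation}\label{eqEuler}
\sum_p(-1)^pb^{(2)}_p(W)=\kappa(L),\qquad\text{where}\quad
\kappa(L)=\sum_{I\in L}\left(-\tfrac12\right)^{|I|}.
\end{equation}
For an orientable surface of genus $g$, the relations $2f_1=3f_2$ and
$f_0-f_1+f_2=2-2g$ give $\kappa(L)=g$. For a closed $3$-manifold, the
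relations $f_2=2f_3$ and $f_3=f_1-f_0$ give
\begin{equation}\label{eqKappaThree}
16\,\kappa(L)=f_1-5f_0+16.
\end{equation}

\subsection{Cocycles}

A \emph{cocycle} with values in $U$ is a map $c\colon W\to U$ with
$c(uv)=c(u)+uc(v)$. Equivalently, it is a collection of vectors
$c_k=c(s_k)$ such that
\begin{equation}\label{eqCocycle}
(1+s_k)c_k=0\quad(k\in V),\qquad
(1-s_l)c_k=(1-s_k)c_l\quad(\{k,l\}\in L).
\end{equation}
Let $Z(U)\subseteq U^V$ be the space of cocycles. We say that $c$
\emph{vanishes on} $T\subseteq V$ if $c_k=0$ for all $k\in T$.

For $U=\ell^2W$, regard $c_k(w)$ as the value of a cochain on the edge
from $s_kw$ to $w$. Then \eqref{eqCocycle} describes the square
summable cellular $1$-cocycles of $\Sigma$. If $W$ is infinite, the
coboundary map is injective on $\ell^2W$, so
\begin{equation}\label{eqBone}
b_1^{(2)}(W)=\dim_WZ(\ell^2W)-1.
\end{equation}

\subsection{Twisting, approximation and fibering}

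Let $\rho$ be a representation of $W$ on a finite-dimensional real
vector space $E$, not necessarily orthogonal. Let $U^\rho=\ell^2(W,E)$
with the left action
\[
(uf)(w)=\rho(u)f(u^{-1}w).
\]
This action is by bounded operators and commutes with right
translations.

\begin{prop}[Boschheidgen--Jaikin-Zapirain \cite{BJ}]\label{propTwist}
For every $r\times n$ matrix $A$ over $\Zo[W]$,
\[
\dim_W\ker\bigl(A\text{ on }(U^\rho)^n\bigr)
=\dim E\cdot\dim_W\ker\bigl(A\text{ on }(\ell^2W)^n\bigr).
\]
\end{prop}

This is proved in \cite{BJ} for all sofic groups, in particular for
residually finite ones. Kielak and Sun \cite{KS} proved it for locally
indicable groups. Their result also suffices here, after restriction
to a locally indicable subgroup of finite index.

\begin{prop}[L\"uck \cite{Lu}]\label{propApprox}
If $\Gamma_j$ is a decreasing sequence of torsion-free normal
subgroups of finite index in $W$ with trivial intersection, then
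$\dim H_p(\Gamma_j;\Qo)/[W:\Gamma_j]$ tends to $b_p^{(2)}(W)$.
\end{prop}

\begin{prop}[Kielak \cite{Ki}]\label{propFiber}
An infinite right-angled Coxeter group $W$ with $b_1^{(2)}(W)=0$
virtually fibers.
\end{prop}

Kielak's theorem concerns infinite finitely generated groups which are
virtually residually finite rationally solvable. Right-angled Coxeter
groups have the latter property by Agol \cite{Ag}.

\section{Preliminary computations}\label{SecComput}

In Sections \ref{SecComput}--\ref{SecContinuation}, $L$ is a flag
triangulation of a closed connected oriented surface. Fix a vertex
$i$. Its link is a cycle without chords, of length $m\geqslant4$.
Label the vertices of this cycle by $S=\{1,\ldots,m\}$ in the positive
cyclic order, starting anywhere.

\subsection{The representation attached to a vertex}

\begin{con}\label{conRep}
Put
\[
a_k=2k,\quad r_k=\sqrt2\quad(1\leqslant k\leqslant m-1),\qquad
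a_m=m,\quad r_m=\sqrt{(m-2)^2-2},
\]
and consider the matrices
\[
R_k=\frac1{r_k}\begin{pmatrix}a_k&r_k^2-a_k^2\\1&-a_k\end{pmatrix},
\qquad k\in S.
\]
They satisfy $R_k^2=1$, $\det R_k=-1$, and
\[
R_kR_l+R_lR_k=\frac{r_k^2+r_l^2-(a_k-a_l)^2}{r_kr_l}\cdot1.
\]
Hence $R_k$ and $R_l$ anticommute whenever $k$ and $l$ are consecutive
in the cycle.

Choose a nonzero finite-dimensional Euclidean space $F$ with pairwise
anticommuting orthogonal involutions $\tau_1,\ldots,\tau_m$, for
example the Clifford algebra of $\Ro^m$ with left multiplications by
its generators. On $E=\Ro^2\otimes F=F\oplus F$ define
\[
\rho(s_k)=R_k\otimes\tau_k\quad(k\in S),\qquad
\rho(s_k)=1\quad(k\notin S).
\]
These are involutions. For consecutive $k,l\in S$ both tensor factors
anticommute, so $\rho(s_k)$ and $\rho(s_l)$ commute. As the cycle has
no chords, $\rho$ is a representation of $W$.
\end{con}

The space $E$ carries the skew-symmetric form
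\[
\omega\bigl((Y,X),(Y',X')\bigr)=\langle Y,X'\rangle-\langle X,Y'\rangle.
\]
Since $\det R_k=-1$ and $\tau_k$ is orthogonal, $\rho(s_k)$ multiplies
$\omega$ by $-1$ for $k\in S$. For $k\notin S$ it preserves $\omega$.

Write $U^\rho=\ell^2(W,F)\oplus\ell^2(W,F)$, and put
\[
\Omega(y,y')=\sum_{w\in W}\omega(y(w),y'(w)),\qquad y,y'\in U^\rho.
\]
The series converges absolutely.

\begin{lemma}\label{lemmaGraphs}
For $k\in S$ there is a bounded self-adjoint operator $A_k$ on
$\ell^2(W,F)$ such that $U^\rho_k=\{(A_kX,X)\}$. For
$1\leqslant k\leqslant m-2$ the difference $B_k=A_{k+1}-A_k$ satisfies
$B_k^2=4B_k$.
\end{lemma}

\begin{proof}
Define $(t_kX)(w)=\tau_kX(s_kw)$. This is a self-adjoint involution,
and
\[
s_k(Y,X)=\frac1{r_k}\bigl(a_kt_kY+(r_k^2-a_k^2)t_kX,\ \ t_kY-a_kt_kX\bigr).
\]
The second coordinate equals $X$ exactly when $Y=(a_k+r_kt_k)X$, and
then the first one equals $Y$. So $A_k=a_k+r_kt_k$.

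For $k\leqslant m-2$ we get $B_k-2=\sqrt2\,(t_{k+1}-t_k)$. The
involutions $t_k$ and $t_{k+1}$ anticommute, because $s_k$ and
$s_{k+1}$ commute. Therefore $(B_k-2)^2=4$.
\end{proof}

\subsection{Areas of polygons}

\begin{lemma}\label{lemmaPositive}
Let $y_0,\ldots,y_{m-1}\in U^\rho$ satisfy $y_0=y_{m-1}=0$ and
$y_k-y_{k-1}\in U^\rho_k$ for $1\leqslant k\leqslant m-1$. Then
\[
\sum_{k=1}^{m-1}\Omega(y_{k-1},y_k)\geqslant0.
\]
If equality holds, then $y_k\in U^\rho_k$ for
$1\leqslant k\leqslant m-1$.
\end{lemma}

\begin{proof}
Write $y_k=(Y_k,X_k)$. By Lemma \ref{lemmaGraphs} we may put
\[
P_k=Y_k-A_kX_k=Y_{k-1}-A_kX_{k-1},\qquad 1\leqslant k\leqslant m-1.
\]
Then $P_1=0$, and $P_k-P_{k+1}=B_kX_k$ for $k\leqslant m-2$. As $A_k$
is self-adjoint,
\begin{align*}
\Omega(y_{k-1},y_k)
&=\langle P_k+A_kX_{k-1},X_k\rangle-\langle X_{k-1},P_k+A_kX_k\rangle\\
&=\langle P_k,X_k-X_{k-1}\rangle.
\end{align*}
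Sum by parts, using $X_0=X_{m-1}=0$, and apply $B_k^2=4B_k$:
\[
\sum_{k=1}^{m-1}\Omega(y_{k-1},y_k)
=\sum_{k=1}^{m-2}\langle B_kX_k,X_k\rangle
=\frac14\sum_{k=1}^{m-2}\|P_k-P_{k+1}\|^2.
\]
If this is zero, then every $P_k$ equals $P_1=0$, that is,
$Y_k=A_kX_k$.
\end{proof}

\begin{rem}
The area of a polygon with sides in prescribed Lagrangian subspaces is
the quadratic form underlying the Maslov index, see \cite{Th}. The
matrices $R_k$ represent hyperbolic reflections in the semicircles
with centers $a_k$ and radii $r_k$. Lemma \ref{lemmaPositive} is an
elementary version of a classical consequence of Meyer's signature
formula \cite{Me}: the intersection form of a surface becomes definite
when it is twisted by a Fuchsian representation.
\end{rem}

\section{Self-intersection of a cocycle}\label{SecIntersect}

We keep the vertex $i$ and the representation $\rho$. Let
$c\in Z(U^\rho)$.

\begin{con}\label{conArea}
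For every triangle $I$ of $L$ put $y_I=\frac18\sum_{u\in W_I}c(u)$.
The cocycle identity gives
\begin{equation}\label{eqPrimitive}
c_k=(1-s_k)y_I\qquad\text{for }k\in I.
\end{equation}
Thus $y_I-y_J\in U^\rho_k$ whenever the triangles $I$ and $J$ contain
$k$. If $c$ vanishes on $I$, then $y_I=0$.

For $k\in V$ let $I_1,\ldots,I_d=I_0$ be the triangles containing $k$,
in the positive cyclic order. Define
\[
\alpha_k(w)=\sum_{q=1}^{d}\omega\bigl(y_{I_{q-1}}(w),y_{I_q}(w)\bigr).
\]
The function $\alpha_k$ on $W$ is absolutely summable, since the $y_I$
are square summable.
\end{con}

Let $\varepsilon\colon W\to\{\pm1\}$ be the character with
$\varepsilon(s_k)=1$ for $k\in S$ and $\varepsilon(s_k)=-1$ for
$k\notin S$. Put $\varphi_k=\varepsilon\alpha_k$. The next lemma says
that the numbers $\varphi_k(w)$, placed on the edges from $w$ to
$s_kw$, form a $1$-cycle in $\Sigma$.

\begin{lemma}\label{lemmaCycle}
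For all $w\in W$ we have $\sum_{k\in V}\varphi_k(w)=0$, and
$\varphi_k(s_kw)=-\varphi_k(w)$ for every $k\in V$.
\end{lemma}

\begin{proof}
Let $I,J$ be the triangles on an edge $\{k,l\}$. Since $L$ is
oriented, the positive cyclic orders at $k$ and at $l$ pass through
$I,J$ in opposite directions. The corresponding terms of $\alpha_k$
and $\alpha_l$ cancel by skew-symmetry. Hence $\sum_k\alpha_k=0$,
which gives the first identity.

Again by skew-symmetry, $\alpha_k$ does not change when one vector is
subtracted from all of $y_{I_0},\ldots,y_{I_d}$. Subtract $y_{I_0}$.
The resulting vectors $f$ lie in $U_k^\rho$, so they satisfy
$f(s_kw)=\rho(s_k)f(w)$. Therefore $\alpha_k(s_kw)=-\alpha_k(w)$ for
$k\in S$, and $\alpha_k(s_kw)=\alpha_k(w)$ for $k\notin S$.
Multiplying by $\varepsilon$ gives the second identity.
\end{proof}

An absolutely summable cycle has zero flux through each wall of
$\Sigma$. This has the following consequence.

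\begin{prop}\label{propFlux}
$\sum_{w\in W}\alpha_i(w)=0$.
\end{prop}

\begin{proof}
Consider the half-space $W^+=\{w\mid\ell(ws_i)>\ell(w)\}$. If
$w\in W^+$ and $s_kw\notin W^+$, then $s_kw=ws_i$ by the exchange
condition. Passing to the abelianization shows that $k=i$. So $w$ lies
in the centralizer of $s_i$, which is $W_S\times\langle s_i\rangle$,
and $w\in W^+$ forces $w\in W_S$. Conversely, for $w\in W_S$ we have
$w\in W^+$ and $s_iw\notin W^+$. Translating by $u\in W$, we see that
the edges leaving $W^+u$ are exactly the edges from $w$ to $s_iw$ with
$w\in W_Su$.

Sum the first identity of Lemma \ref{lemmaCycle} over $w\in W^+u$. The
series converges absolutely. By the second identity, the terms
$\varphi_k(w)$ with $s_kw\in W^+u$ cancel in pairs. What remains is
\[
\sum_{w\in W_Su}\varphi_i(w)=0.
\]
The character $\varepsilon$ is constant on $W_Su$, so the sum of
$\alpha_i$ over this coset vanishes. Now add over all cosets.
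\end{proof}

\begin{rem}\label{remGeometry}
Here is a geometric interpretation of the computation. Removing small
neighborhoods of the vertices from $\Sigma$ leaves a $3$-manifold
whose boundary is $L\times W$. This is the collar model, see Section
\ref{SecCollar}. The cocycle $c$ is dual to a $2$-cycle in this
manifold, and $\varphi$ plays the role of its self-intersection.
Adding one vector $y$ to all $y_I$ changes the $2$-cycle by the
boundary class $[L]\otimes y$, and leaves $\varphi$ unchanged. This
corresponds to the socle property of boundary classes in \cite{Ay}.
The genus of $L$ plays no part.
\end{rem}

\section{Cocycles on surfaces}\label{SecContinuation}

\begin{prop}\label{propContinuation}
Suppose that $c\in Z(\ell^2W)$ vanishes on the two triangles which
contain an edge $\{i,l\}$. Then $c$ vanishes on the star of $i$.
\end{prop}

\begin{proof}
Label the link of $i$ so that $l=m$, and let $\rho$ be given by
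Construction \ref{conRep}. For a module $U$ let $Z'(U)$ be the space
of cocycles vanishing on $\{i,1,m-1,m\}$. Let $Z''(U)\subseteq Z'(U)$
be the space of cocycles vanishing on $\{i\}\cup S$.

(1) We claim that $Z'(U^\rho)=Z''(U^\rho)$. Take $c\in Z'(U^\rho)$ and
apply Construction \ref{conArea}. Put $y_0=y_{\{i,m,1\}}$ and
$y_k=y_{\{i,k,k+1\}}$ for $1\leqslant k\leqslant m-1$. Then
$y_0=y_{m-1}=0$ and $y_k-y_{k-1}\in U_k^\rho$. By Proposition
\ref{propFlux},
\[
\sum_{k=1}^{m-1}\Omega(y_{k-1},y_k)=\sum_{w\in W}\alpha_i(w)=0.
\]
Lemma \ref{lemmaPositive} gives $y_k\in U^\rho_k$. Hence $c_k=0$ for
$1\leqslant k\leqslant m-1$ by \eqref{eqPrimitive}, which proves the
claim.

(2) By \eqref{eqCocycle}, each of $Z'(U)$ and $Z''(U)$ is the kernel
on $U^V$ of a matrix over $\Zo[W]$, and these two matrices do not
depend on $U$. Proposition \ref{propTwist} and step (1) imply
\[
\dim_WZ'(\ell^2W)=\dim_WZ''(\ell^2W).
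\]
Both spaces are closed and invariant under right translations, and one
contains the other. Its orthogonal complement in the larger space has
dimension zero, and is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSurface}]
Take an edge $\{i,l\}$ and let $\{i,l,a\}$, $\{i,l,b\}$ be the
triangles containing it. The vertices $a,b$ are not adjacent, since
$L$ is flag of dimension $2$. So $W_{\{a,b\}}$ is infinite.

Let $c\in Z(\ell^2W)$ satisfy $c_a=c_b=0$. By \eqref{eqCocycle}, the
vectors $c_i$ and $c_l$ are fixed by $W_{\{a,b\}}$. An infinite
subgroup fixes no nonzero vector of $\ell^2W$, so $c_i=c_l=0$. By
Proposition \ref{propContinuation}, $c$ vanishes on the star of $i$.
If $c$ vanishes on the star of a vertex, then it vanishes on both
triangles at each edge from that vertex, and hence on the stars of all
its neighbors. As $L$ is connected, $c=0$.

Thus $c\mapsto(c_a,c_b)$ is an injective bounded equivariant map from
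$Z(\ell^2W)$ to $\ker(1+s_a)\oplus\ker(1+s_b)$. The target has
dimension $\frac12+\frac12=1$, so $b_1^{(2)}(W)=0$ by \eqref{eqBone}.

We have $b^{(2)}_0(W)=0$ because $W$ is infinite. Orient the triangles
coherently. A cycle in $\Cc_3(L;\ell^2W)$ then has the same component
on all triangles. This component is fixed by $W$, so it is zero, and
$b_3^{(2)}(W)=0$. There are no chains in higher degrees. Now
\eqref{eqEuler} gives $b_2^{(2)}(W)=\kappa(L)=g$.
\end{proof}

\section{Finite covers}\label{SecCovers}

\subsection{Growth of homology}

Let $L$ be any finite flag complex and $\ko$ any field. Exhausting
sequences in $W=W_L$ exist, since $W$ has countably many subgroups of
finite index. They have trivial intersection by residual finiteness.
Fix one, and put
\[
N_j=[W:\Gamma_j],\qquad U^j=\ko[W/\Gamma_j].
\]
Then $\dim U^j_I=2^{-|I|}N_j$ for every simplex $I$.

Let $K$ be a full subcomplex of $L$ and $\Lambda_j=\Gamma_j\cap W_K$.
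The complex $\Cc_*(K;U^j)$ is the cellular chain complex of the part
of $\Sigma/\Gamma_j$ formed by the cubes of types $I\in K$. This part
has $N_j/[W_K:\Lambda_j]$ components, each aspherical with fundamental
group isomorphic to $\Lambda_j$. Put
\[
\eta_p(K)=\limsup_{j\to\infty}\frac{\dim\Hc_p(K;U^j)}{N_j}
=\limsup_{j\to\infty}\frac{\dim H_p(\Lambda_j;\ko)}{[W_K:\Lambda_j]}.
\]
Item (3) below is the vertex deletion argument of \cite{DO}.

\begin{lemma}\label{lemmaGrowth}\mbox{}
\begin{enumerate}
\item If $W_K$ is infinite, then $\eta_0(K)=0$.
\item If $W_K$ virtually fibers, then $\eta_1(K)=0$.
\item If $k$ is a vertex of $K$, and $K-k$ is the full subcomplex on
the other vertices of $K$, then
\begin{align*}
\eta_p(K)&\leqslant\eta_p(K-k)+\tfrac12\eta_{p-1}(\lk_Kk),\\
\eta_p(K-k)&\leqslant\eta_p(K)+\tfrac12\eta_p(\lk_Kk).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subgroups $\Lambda_j$ have trivial intersection, so
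$[W_K:\Lambda_j]\to\infty$.

(2) Every subgroup of finite index in $W_K$ contains $\Lambda_j$ for
large $j$, as one sees by taking its preimage under the retraction
$W\to W_K$. Let $P\subseteq W_K$ have finite index, and let
$\psi\colon P\to\Zo$ be a surjection whose kernel is generated by $d$
elements. For large $j$ we have $\Lambda_j\subseteq P$. Put
\[
p_j=[\ker\psi:\ker\psi\cap\Lambda_j],\qquad q_j=[\Zo:\psi(\Lambda_j)].
\]
Then $q_j\to\infty$, because each $\psi^{-1}(n\Zo)$ eventually
contains $\Lambda_j$. By Schreier's bound, $\Lambda_j$ is generated by
$dp_j+1$ elements, while $[W_K:\Lambda_j]\geqslant p_jq_j$.

(3) The quotient of $\Cc_*(K;U^j)$ by $\Cc_*(K-k;U^j)$ is
$\Cc_{*-1}(\lk_Kk;U^j_k)$. The parity of the number of letters $s_k$
is well defined on $W/\Gamma_j$. It splits $U^j$, as a module over
$W_{\lk_Kk}$, into two copies of $U^j_k$. Both inequalities now follow
from the long exact sequence.
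\end{proof}

\subsection{Surfaces and their subcomplexes}

\begin{prop}\label{propSubsurface}
Let $M$ be a full subcomplex of $L$ which is a closed connected
orientable surface of genus $g$. Then $W_M$ virtually fibers, and
$\dim\Hc_p(M;U^j)/N_j$ tends to $g$ for $p=2$ and to $0$ otherwise.
Every full subcomplex $K$ of $M$ satisfies $\eta_2(K)\leqslant g$.
\end{prop}

\begin{proof}
The group $W_M$ virtually fibers by Theorem \ref{thmSurface} and
Proposition \ref{propFiber}. So $\eta_0(M)=\eta_1(M)=0$ by Lemma
\ref{lemmaGrowth}. The space $\Hc_3(M;U^j)$ is isomorphic to the space
of $W_M$-fixed vectors in $U^j$, whose dimension equals that of
$\Hc_0(M;U^j)$. Hence $\eta_3(M)=0$. The Euler characteristic of
$\Cc_*(M;U^j)$ is $\kappa(M)N_j=gN_j$, which gives the limit in
degree~$2$.

Let $C$ be a full subcomplex of the link of a vertex in $M$. If $C$ is
not the whole link, it is a forest and $\Hc_2(C;U^j)=0$. If it is the
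whole link, then $\Hc_2(C;U^j)$ is the space of vectors fixed by the
infinite group $W_C$. In both cases $\eta_2(C)=0$. Delete the vertices
of $M$ outside $K$ one at a time. By Lemma \ref{lemmaGrowth}(3), the
number $\eta_2$ does not increase.
\end{proof}

The case $M=L$ is Theorem \ref{thmGrowth}. We also obtain an extension
of the planarity criterion of \cite{DO} to all genera.

\begin{cor}\label{corGenus}
If a flag complex $K$ is a subcomplex of some triangulation of the
closed orientable surface of genus $g$, then
$b_2^{(2)}(W_K)\leqslant g$.
\end{cor}

\begin{proof}
Subdivide the triangulation barycentrically relative to $K$. A simplex
of the resulting complex $L$ consists of a simplex $J\in K$ and the
barycenters of a chain of simplices which contain $J$ and are not in
$K$. So $L$ is flag and $K$ is full in $L$. Apply Proposition
\ref{propSubsurface} with $\ko=\Qo$, and Proposition \ref{propApprox}
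to $W_K$.
\end{proof}

\section{Examples}\label{SecExamples}

\subsection{Complete bipartite graphs}

Let $K=K_{a,b}$ with $a,b\geqslant2$. Then $W_K$ is the direct product
of two free products of groups of order $2$, with $a$ and $b$ factors.
The K\"unneth formula gives $b_2^{(2)}(W_K)=(a-2)(b-2)/4$. By Ringel's
classical theorem, the genus of $K_{a,b}$ is this number rounded up.
Thus Corollary \ref{corGenus} gives the exact genus for this family.

\subsection{Incoherent groups}

Let $L$ be an orientable flag surface of genus $g\geqslant1$. Theorem
\ref{thmGrowth} provides a subgroup $P$ of finite index, which we may
take torsion-free, and a surjection $\psi\colon P\to\Zo$ with finitely
generated kernel. This kernel is not finitely presented. Otherwise the
groups $P_n=\psi^{-1}(n\Zo)\cong\ker\psi\rtimes\Zo$ would have
presentations with a bounded number of relations, and
$\dim H_2(P_n;\Qo)$ would be bounded. But the Euler characteristic of
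the $3$-dimensional complex $\Sigma/P_n$ shows that
$\dim H_2(P_n;\Qo)\geqslant g[W:P_n]-1$. So $W_L$ is incoherent.

\section{The collar model of a reflection group}\label{SecCollar}

Let $L$ be a connected flag complex. We keep the notation of Section
\ref{SecCovers}.

\begin{con}
For $k\in V$ let $D_k\subset|L|$ be the closed star of $k$ in the
barycentric subdivision. Put
\[
\wh{X}_j=\bigl(|L|\times[0,1]\times W/\Gamma_j\bigr)/\!\sim,
\]
where $(x,0,w)\sim(x,0,s_kw)$ for $x\in D_k$. This is the collar model
of \cite{Ay}, with the finite group $W/\Gamma_j$ in place of the
torus. Its free end consists of $N_j$ copies of $L$, and coning off
each of them produces $\Sigma/\Gamma_j$.
\end{con}

We shall see that almost all of the $1$-dimensional homology of the
free end dies in $\wh{X}_j$, and so gives rise to $2$-dimensional
homology of $\Sigma/\Gamma_j$. It is convenient to argue algebraically,
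with the double complex suggested by covering $\wh{X}_j$ with the
preimages of open stars of $L$.

\begin{prop}\label{propCollar}
Suppose that $W_{\lk k}$ virtually fibers for every vertex $k$, and
that $W_{\st I}$ is infinite for every edge $I$. Then $\eta_1(L)=0$
and
\[
\liminf_{j\to\infty}\frac{\dim\Hc_2(L;U^j)}{N_j}\geqslant\dim H_1(L;\ko).
\]
\end{prop}

\begin{proof}
Write $U=U^j$. The conditions $J\in\st I$ and $I\in\st J$ both mean
that $I\cup J\in L$. So for $p,q\geqslant0$ we have a double complex
\[
\mathcal{D}_{p,q}=\bigoplus_{|I|=q+1}\Cc_p(\st I;U)
=\bigoplus_{|J|=p}C_q(\st J;\ko)\otimes U_J,
\]
where $C_q$ denotes ordinary unreduced simplicial chains. Let
$\mathbb{H}_*$ be its total homology.

Take homology in the direction $q$ first. For $J\neq\emptyset$ the
star of $J$ is contractible, while $\st\emptyset=L$. Hence the second
page of the spectral sequence has $\Hc_p(L;U)$ at the position
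$(p,0)$, has $H_q(L;\ko)\otimes U$ at the position $(0,q)$ for
$q\geqslant1$, and vanishes elsewhere. In low degrees we get an exact
sequence
\begin{equation}\label{eqCollar}
\Hc_2(L;U)\longrightarrow H_1(L;\ko)\otimes U\longrightarrow
\mathbb{H}_1\longrightarrow\Hc_1(L;U)\longrightarrow0.
\end{equation}

Taking homology in the direction $p$ first gives
\[
\dim\mathbb{H}_1\leqslant\sum_{k\in V}\dim\Hc_1(\st k;U)
+\sum_{|I|=2}\dim\Hc_0(\st I;U).
\]
Each group $W_{\st k}=W_{\lk k}\times\Zo/2$ virtually fibers. By Lemma
\ref{lemmaGrowth} the right-hand side is $o(N_j)$. Both statements now
follow from \eqref{eqCollar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmThree}]
The vertex links of $L$ are flag $2$-spheres, and they are full
subcomplexes. By Proposition \ref{propSubsurface} their groups
virtually fiber. The link of an edge is a cycle of length at least
$4$, so the group of its star is infinite. Thus Proposition
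\ref{propCollar} applies.

Build $L$ from the empty complex by adding one vertex at a time,
through full subcomplexes. At each step the link of the new vertex is
a full subcomplex of a vertex link of $L$, so it has $\eta_2=0$ by
Proposition \ref{propSubsurface}. Lemma \ref{lemmaGrowth}(3) gives
$\eta_3(L)=0$.

The complex $\Cc_*(L;U^j)$ lies in degrees $0,\ldots,4$ and has Euler
characteristic $\kappa(L)N_j$. Therefore
\[
\kappa(L)N_j\geqslant
\dim\Hc_2(L;U^j)-\dim\Hc_1(L;U^j)-\dim\Hc_3(L;U^j).
\]
Divide by $N_j$ and let $j\to\infty$. We get
$\kappa(L)\geqslant\dim H_1(L;\ko)$, which is the required inequality
by \eqref{eqKappaThree}.
\end{proof}

The same proposition carries the vanishing of $b_1^{(2)}$ to higher
dimensions. Recall that a pseudomanifold without boundary is
\emph{normal} if it is connected and all its links of dimension at
least $1$ are connected.

\begin{cor}
If $L$ is a flag orientable normal pseudomanifold of dimension at
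least $2$, then $b_1^{(2)}(W_L)=0$ and $W_L$ virtually fibers.
\end{cor}

\begin{proof}
In dimension $2$ the complex $L$ is an orientable surface, and
Theorems \ref{thmSurface} and \ref{thmGrowth} apply. In higher
dimensions the vertex links are again flag orientable normal
pseudomanifolds, so their groups virtually fiber by induction. The
link of an edge is not a simplex, so the group of its star is
infinite. Proposition \ref{propCollar} with $\ko=\Qo$ and Proposition
\ref{propApprox} give $b_1^{(2)}(W_L)=0$. It remains to apply
Proposition \ref{propFiber}.
\end{proof}

\end{document}
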